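\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ranking}{\textsc{Ranking}}
\newcommand{\greedy}{\textsc{Greedy}}
\newcommand{\random}{\textsc{Random}}
\newcommand{\newest}{\textsc{Newest}}
\newtcolorbox{graybox}{boxrule=0pt,arc=0pt,colback=black!10}

\title{Greedy with Arbitrary Priorities Is $0.58$-Competitive\\ on General Graphs with Random Vertex Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

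\begin{document}
\maketitle

We consider online matching in general graphs whose vertices arrive in uniformly random order. A greedy algorithm matches each arriving vertex to an unmatched earlier neighbor whenever there is one. \ranking{} is the greedy algorithm that picks the oldest such neighbor. Its guarantee was recently raised to $0.5469$ by Derakhshan, Roghani, Saneian, and Yu [SODA 2026], and then to $0.560$ by Derakhshan and Yu. Both proofs use the oldest-first rule and solve large linear programs by computer.

We show that a better guarantee holds whichever priorities are used. If every vertex picks according to an arbitrary preference list, fixed in advance, then the expected size of the matching is at least $0.58$ times the fractional matching number. The same holds for a uniformly random choice, for newest-first, and for \ranking{}. To our knowledge, no bound above $1/2$ was known for arbitrary lists. We also show that no guarantee for this whole class can exceed $2/3$, even on bipartite graphs.

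The usual obstacle in general graphs is that the arrival of a vertex can cost a neighbor its match. We avoid analyzing this event. We observe instead that the expected size of the greedy matching is superadditive in time. This lets us count early edges for more than one and late edges for less, after which the event no longer matters. The resulting constraints have a closed-form solution, and the proof can be checked by hand.

\section{Introduction}

Every maximal matching has at least half the size of a maximum matching. A long line of work asks which kinds of randomness let a greedy algorithm do better. A uniformly random order of the edges does not~\cite{DF91}. A uniformly random order of the vertices, combined with random choices of neighbors, does~\cite{ADFS95}. The most successful algorithm of this kind is \ranking{}, which goes back to Karp, Vazirani, and Vazirani~\cite{KVV90}. On general graphs it is studied in two models.

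\paragraph{Online Matching with Random Vertex Arrivals.} An unknown graph is revealed one vertex at a time, in uniformly random order, and each vertex brings its edges to earlier vertices. We call a vertex \emph{waiting} if it has arrived and is unmatched. The algorithm may match the new vertex to a waiting neighbor, and this decision is final. In this model, \ranking{} picks the waiting neighbor that arrived first (see the appendix of~\cite{DRSY26}).

\paragraph{Oblivious Matching.} Here the vertices are known and the edges are hidden~\cite{GT12}. The algorithm probes pairs of unmatched vertices and must keep every edge it finds. It can simulate the online model by drawing a random vertex order and letting each vertex probe its predecessors.

\medskip
On bipartite graphs, the ratio of \ranking{} is at least $0.696$~\cite{MY11}, a bound recently raised to $0.698$~\cite{PT26}. On general graphs, the known bound has moved from $0.523$~\cite{CCWZ18} to $0.5469$~\cite{DRSY26} and then to $0.560$~\cite{DY26}. These analyses study how the output changes when the rank of one vertex is moved, and they rely on older neighbors being preferred.

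Is this preference needed? When only one side of a bipartite graph arrives in random order, Goel and Mehta~\cite{GM08} showed that greedy with fixed tie-breaking is already $(1-1/e)$-competitive. We are not aware of a counterpart for general graphs in the online model. The question also matters in matching markets, where priorities are often set by considerations other than the size of the matching. Priority and last-come-first-served policies are standard in the queueing literature on such markets~\cite{MM16}.

The closest earlier result is due to Tang, Wu, and Zhang~\cite{TWZ23}. Their Random Decision Order algorithm also combines a random vertex order with arbitrary preferences, and its ratio on general graphs lies between $0.531$ and $0.625$. It lets a vertex pick a \emph{later} neighbor, so it does not run in the online model above.

\paragraph{Our Contribution.} We analyze \greedy{} under every \emph{priority rule} (Definition~\ref{def:rule}). Such a rule may compare two candidates by their identities and by which of them arrived first. It may be chosen by an adversary who knows the graph. Let $\nu_f(G)$ denote the fractional matching number of $G$, which is at least the size of a maximum matching.

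\begin{graybox}
\begin{theorem}\label{thm:main}
For every graph $G$ and every priority rule, \greedy{} with uniformly random vertex arrivals outputs a matching of expected size at least $0.58\,\nu_f(G)$.
\end{theorem}
\end{graybox}

As one special case, the theorem improves the bound of $0.560$ in~\cite{DY26} for \ranking{}, in both models. It also covers the one-pass greedy algorithm on a stream of vertices in random order, when an adversary fixes the order within each adjacency list.

The choice of rule does still matter. Let \newest{} be the rule that picks the most recent waiting neighbor.

\begin{theorem}\label{thm:upper}
The competitive ratio of \newest{} is at most $2/3$, even on bipartite graphs.
\end{theorem}

Thus the best guarantee common to all priority rules lies in $[0.58,\,2/3]$. We do not determine it. We also fall short of the natural goal for \ranking{} itself: we do not decide whether it reaches $2/3$, or its bipartite ratio, on general graphs.

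\section{Our Techniques}

We use gain sharing, introduced by Devanur, Jain, and Kleinberg~\cite{DJK13}. Each selected edge divides its value between its endpoints, and we lower bound $\E[g(u)+g(v)]$ for every edge $uv$, where $g$ denotes the gain. As in~\cite{TWZ23}, the split depends on when the edge is selected and on which endpoint makes the choice.

\paragraph{The Difficulty in General Graphs.} Suppose that $u$ arrives first and is matched before $v$ arrives. In a bipartite graph, $v$ then does at least as well as it would have done without $u$. In a general graph, $u$ may have taken the only other neighbor of $v$. Earlier work handles this by paying compensation to $v$~\cite{HKTWZZ20,TWZ23}, by tracking the backup of $v$~\cite{DRSY26}, or by doing both~\cite{DY26}.

We simply credit $v$ with nothing. On its own, this cannot beat $1/2$. It allows a scenario in which the first endpoint of every optimal edge is matched almost at once and the second is never matched.

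\paragraph{Superadditivity in Time.} Place the arrivals uniformly in $[0,1]$, and let $F(t)$ be the expected number of edges selected by time $t$. In the scenario above, three quarters of the edges are selected by time $1/2$. This cannot happen. The second half of the vertices is a random sample just like the first half, and the vertices left over from the first half cannot make the matching smaller. More generally,
\[
F(1)\ \ge\ F(T)+F(1-T)\qquad\text{for every }T\in[0,1].
\]

\paragraph{Reweighting the Edges.} Averaging over $T$ shows that an edge selected at time $t$ may be given value $W(t)$ in place of $1$, for any nonnegative decreasing $W$ with $W(t)+W(1-t)=2$. Losing $u$ early is then offset by the high value of the edge that took it.

\paragraph{Paying for Wrong Choices.} One loss remains. The vertex $v$ may find $u$ waiting and pick somebody else. But a waiting vertex has not yet influenced the algorithm, so $v$ would also have been matched on arrival had $u$ come later. We therefore give the arriving endpoint the larger share of each edge. The surplus that $v$ collects when it precedes $u$ pays for its wrong choices when it follows $u$. This leads to two differential inequalities, which we solve explicitly.

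\section{Preliminaries}

\subsection{Graph and Rank Notation}

Let $G=(V,E)$ be a finite simple graph, and let $N(v)$ be the neighborhood of $v$. A fractional matching is a vector $z\in\mathbb{R}_{\ge0}^E$ with $\sum_{e\ni v}z_e\le1$ for all $v$, and $\nu_f(G)$ is the largest value of $\sum_e z_e$.

Each vertex $v$ has an independent uniform \emph{rank} $x_v\in[0,1]$ and arrives at time $x_v$. The resulting order $\sigma$ is uniform. Ties have probability zero and are ignored. The algorithm sees only the order. For an edge $e=uv$ we write $t_e=\max\{x_u,x_v\}$. This is the only time at which $e$ can be selected.

\subsection{The \greedy{} Algorithm}

\begin{definition}[Priority rule]\label{def:rule}
A \emph{priority rule} on $G$ specifies, for each vertex $v$ and each order $\sigma$ of $V$, a strict total order $\succ_v^\sigma$ on $N(v)$. For all $a,b\in N(v)$, whether $a\succ_v^\sigma b$ may depend on $\sigma$ only through the relative order of $a$ and $b$.
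\end{definition}

Fixed preference lists, \ranking{}, and \newest{} are priority rules. Our bound holds for each rule, so it also holds for a rule drawn at random independently of $\sigma$. In particular, it holds for \random{}, which picks a uniformly random waiting neighbor: each vertex chooses only once, so this is the same as using independent uniformly random lists. From now on we fix one priority rule.

\paragraph{Vertex-Iterative View.} When $v$ arrives, it is matched to its most preferred waiting neighbor. If it has no waiting neighbor, it waits.

\paragraph{Greedy Probing View.} List the edges by increasing $t_e$. Edges with the same later endpoint are listed in the order of that endpoint's preference. Scan the list and select each edge whose endpoints are both unmatched.

\medskip
For $S\subseteq V$, let $M(S)$ be the output on $G[S]$ with the same ranks and preferences, and let $M=M(V)$. The probing list of $S$ is obtained from that of $V$ by removing the edges that are not inside $S$. The following fact is immediate from the definitions.

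\begin{fact}\label{fact:basic}
The matching $M(S)$ depends only on $S$ and on the relative order of its vertices. In the run on $S$, the edges selected up to any given time form the matching $M(S')$, where $S'$ is the set of vertices of $S$ that have arrived by then.
\end{fact}

\section{Structural Properties of \greedy{}}

\subsection{Removing a Vertex}

The next lemma is a standard consequence of the alternating path property of greedy matchings; see, for example,~\cite{HKTWZZ20,TWZ23,DRSY26}. We include its proof.

\begin{lemma}\label{lem:delete}
Fix the ranks, and let $w\in S\subseteq V$.
\begin{enumerate}
\item If $w$ is unmatched in $M(S)$, then $M(S\setminus\{w\})=M(S)$.
\item In all cases, $|M(S\setminus\{w\})|\le|M(S)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Removing rejected edges from the probing list does not change the output. This proves (1).

For (2), scan the list of $S$ in two parallel runs. In the second run, mark $w$ as unavailable from the start, so that this run outputs $M(S\setminus\{w\})$. We claim that the two sets of available vertices always differ in exactly one vertex $z$. Initially $z=w$. An edge that avoids $z$ is treated in the same way by both runs. An edge $zz'$ is rejected by the run in which $z$ is unavailable. If the other run also rejects it, nothing changes. If the other run selects it, then $z$ is unavailable in both runs and $z'$ becomes the only difference. This proves the claim.

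At the end, the runs have $2|M(S)|$ and $2|M(S\setminus\{w\})|+1$ unavailable vertices, respectively. These numbers differ by one, so $|M(S)|-|M(S\setminus\{w\})|\in\{0,1\}$.
\end{proof}

\subsection{Cutting the Arrival Sequence}

\begin{lemma}\label{lem:cut}
Fix the ranks and a time $T\in[0,1]$. Let $A=\{v:x_v\le T\}$ and $B=V\setminus A$. Then
\[
|M|\ \ge\ |M(A)|+|M(B)|.
\]
\end{lemma}

\begin{proof}
By time $T$, the run on $V$ has selected $M(A)$. Let $L\subseteq A$ be the set of vertices waiting at that time. Since $M(A)$ is maximal in $G[A]$, the set $L$ is independent. Hence the run on $L\cup B$ selects no edge up to time $T$, and its waiting set at time $T$ is also $L$. From then on the two runs make the same decisions, so
\[
|M|=|M(A)|+|M(L\cup B)|.
\]
Now remove the vertices of $L$ one at a time. Lemma~\ref{lem:delete}(2) gives $|M(L\cup B)|\ge|M(B)|$.
\end{proof}

Define $F(t)=\E\,|\{e\in M:t_e\le t\}|$, so that $F(1)=\E|M|$.

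\begin{corollary}[Superadditivity]\label{cor:super}
For every $T\in[0,1]$, we have $F(1)\ge F(T)+F(1-T)$.
\end{corollary}

\begin{proof}
By Fact~\ref{fact:basic}, $\E|M(A)|=F(T)$. The set $B$ contains each vertex independently with probability $1-T$, and given $B$, its order is uniform. The same is true of $\{v:x_v\le1-T\}$. So Fact~\ref{fact:basic} also gives $\E|M(B)|=F(1-T)$. Take expectations in Lemma~\ref{lem:cut}.
\end{proof}

\section{Time-Weighted Gain Sharing}

\subsection{Reweighting the Edges}

\begin{definition}[Weight function]
A \emph{weight function} is a nonincreasing function $W:[0,1]\to[0,2]$ such that $W(t)+W(1-t)=2$ for all $t\ne1/2$.
\end{definition}

\begin{lemma}\label{lem:weight}
For every weight function $W$, we have $\E\sum_{e\in M}W(t_e)\le\E|M|$.
\end{lemma}

\begin{proof}
The function $W/2$ is nonincreasing and takes values in $[0,1]$. So there is a random variable $T\in[0,1]$, independent of the ranks, with $\Pr[T\ge t]=W(t)/2$ for almost every $t\in[0,1]$. For almost every $t$, we then also have
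\[
\Pr[1-T\ge t]=1-W(1-t)/2=W(t)/2 .
\]
Each $t_e$ has a density, so the exceptional values of $t$ do not matter. Hence
\[
\E\sum_{e\in M}W(t_e)=\E\sum_{e\in M}\bigl(\mathbf 1[t_e\le T]+\mathbf 1[t_e\le 1-T]\bigr)=\E_T\bigl[F(T)+F(1-T)\bigr].
\]
By Corollary~\ref{cor:super}, this is at most $F(1)$.
\end{proof}

\subsection{Prices and Gains}

When an edge is selected at time $t$, its waiting endpoint receives a \emph{price} $p(t)$ and its arriving endpoint receives $W(t)-p(t)$. Unmatched vertices receive nothing. Let $g(v)$ be the amount that $v$ receives, so that
\begin{equation}\label{eq:total}
\sum_{v\in V}g(v)=\sum_{e\in M}W(t_e).
\end{equation}
We use the abbreviations
\[
K(t)=(1-t)\,p(t),\qquad D(t)=(1-t)\bigl(W(t)-2p(t)\bigr).
\]

\begin{definition}[Feasible pair]\label{def:feasible}
A pair $(W,p)$ is \emph{feasible} if $W$ is a weight function, $0\le2p\le W$, the function $K$ is absolutely continuous on $[0,1]$, and for almost every $t$,
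\begin{align}
W(t)+K'(t)&\ \ge\ 0,\label{eq:wait}\\
W(t)-p(t)+K'(t)&\ \ge\ -D(t)/t.\label{eq:choice}
\end{align}
Its \emph{value} is $\Gamma=2\int_0^1K(t)\,dt$.
\end{definition}

For a feasible pair, the function $D$ and all gains are nonnegative.

\section{Lower Bounding the Gain of a Fixed Edge}

Fix a feasible pair, an edge $uv\in E$, and the ranks of all vertices other than $u$ and $v$. Write $x=x_u$ and $y=x_v$, and let $h(x,y)=g(u)+g(v)$. We need two quantities.
\begin{itemize}
\item Let $s_u(t)=1$ if, in the run on $V\setminus\{u,v\}$, some neighbor of $u$ is waiting at time $t$. Otherwise let $s_u(t)=0$. Define $s_v(t)$ in the same way.
\item Let $\tau(x)\in[x,1]$ be the time at which $u$ is matched in the run on $V\setminus\{v\}$ when its rank is $x$. Let $\tau(x)=1$ if it is never matched.
\end{itemize}

\begin{claim}\label{claim:cases}
For almost all $x<y$, the following hold.
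\begin{enumerate}
\item If $s_u(x)=1$, then $h(x,y)\ge W(x)-p(x)$.
\item If $s_u(x)=0$ and $y>\tau(x)$, then $h(x,y)\ge p(\tau(x))$.
\item If $s_u(x)=0$ and $y<\tau(x)$, then $h(x,y)\ge W(y)-s_v(y)\,p(y)$.
\end{enumerate}
\end{claim}

\begin{proof}
The run on $V$ agrees with the run on $V\setminus\{u,v\}$ before time $x$, and with the run on $V\setminus\{v\}$ before time $y$. In case (1), $u$ is therefore matched on arrival. In case (2), it waits and is picked at time $\tau(x)$. In both cases we count only $g(u)$.

In case (3), $u$ is waiting when $v$ arrives. Apply Lemma~\ref{lem:delete}(1) to $u$ and the set of vertices that arrive before time $y$. It shows that the other waiting vertices are exactly those waiting at time $y$ in the run on $V\setminus\{u,v\}$. If $s_v(y)=0$, then $u$ is the only waiting neighbor of $v$, so $uv$ is selected and $h(x,y)=W(y)$. If $s_v(y)=1$, then $v$ is still matched on arrival, so $g(v)=W(y)-p(y)$.
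\end{proof}

The claim never uses anything that happens after the first of $u$ and $v$ is matched. This is why odd cycles cause no trouble.

\begin{claim}\label{claim:row}
For almost every $x$,
\[
\int_x^1h(x,y)\,dy\ \ge\ K(x)+s_u(x)D(x)-\int_x^1 s_v(y)\frac{D(y)}{y}\,dy .
\]
\end{claim}

\begin{proof}
Suppose that $s_u(x)=1$. By Claim~\ref{claim:cases}(1), the left side is at least
\[
(1-x)\bigl(W(x)-p(x)\bigr)=K(x)+D(x).
\]
This suffices because $D\ge0$.

Suppose that $s_u(x)=0$, and write $\tau=\tau(x)$. By parts (2) and (3) of Claim~\ref{claim:cases}, the left side is at least
\[
K(\tau)+\int_x^{\tau}\bigl(W(y)-s_v(y)p(y)\bigr)\,dy
= K(x)+\int_x^{\tau}\bigl(W(y)-s_v(y)p(y)+K'(y)\bigr)\,dy .
\]
The last integrand is at least $-s_v(y)D(y)/y$. This is \eqref{eq:wait} when $s_v(y)=0$, and it is \eqref{eq:choice} when $s_v(y)=1$. Since this lower bound is nonpositive, we may extend its integral from $[x,\tau]$ to $[x,1]$.
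\end{proof}

\begin{lemma}\label{lem:edge}
For a feasible pair of value $\Gamma$, every edge $uv$ satisfies $\E[g(u)+g(v)]\ge\Gamma$.
\end{lemma}

\begin{proof}
Integrate Claim~\ref{claim:row} over $x$. In the last term, each $y$ is counted for $x\in(0,y)$, which cancels the factor $1/y$. So
\[
\iint_{x<y}h(x,y)\,dx\,dy\ \ge\ \int_0^1K(t)\,dt+\int_0^1\bigl(s_u(t)-s_v(t)\bigr)D(t)\,dt .
\]
Exchanging the roles of $u$ and $v$ gives
\[
\iint_{y<x}h(x,y)\,dx\,dy\ \ge\ \int_0^1K(t)\,dt+\int_0^1\bigl(s_v(t)-s_u(t)\bigr)D(t)\,dt .
\]
The two right sides sum to $\Gamma$. Finally, average over the ranks of the other vertices.
\end{proof}

\begin{remark}
Constraint~\eqref{eq:choice} is needed only because $v$ may pass over $u$. If $u$ and $v$ are each other's first choice, then case (3) always gives $W(y)$, and this constraint can be dropped. The functions $W(t)=2(1-t)$ and $p(t)=1-t$ satisfy all the other conditions and give $2\int_0^1K=2/3$. So in this analysis, the whole gap to $2/3$ is the cost of wrong choices.
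\end{remark}

\section{An Explicit Solution}

We make \eqref{eq:choice} tight everywhere and \eqref{eq:wait} tight on $[0,1/2]$. Let
\[
C=\frac{e^2}{4(e-2)},\qquad \omega(t)=e^{-1/t}\Bigl(1+\frac1t\Bigr),\qquad\text{so that}\qquad\omega'(t)=\frac{e^{-1/t}}{t^3}>0 .
\]
Define
\[
W(t)=\begin{cases}C\,\omega(1-t),&t<\frac12,\\[2pt] 2-C\,\omega(t),&t\ge\frac12,\end{cases}
\qquad
p(t)=\begin{cases}C\,e^{-1/(1-t)},&t<\frac12,\\[4pt]
\displaystyle\Bigl(\frac{t}{1-t}\Bigr)^{2}\int_t^1W(s)\,\frac{1-s}{s^3}\,ds,&\frac12\le t<1,\end{cases}
\]
and let $p(1)=W(1)/2$.

\begin{lemma}\label{lem:feasible}
The pair $(W,p)$ is feasible.
\end{lemma}

\begin{proof}
\emph{The weight function.} Since $8/3<e<11/4$, we have
\begin{equation}\label{eq:ends}
C\,\omega(1/2)=\frac{3}{4(e-2)}>1,\qquad C\,\omega(1)=\frac{2C}{e}=\frac{e}{2(e-2)}<2 .
\end{equation}
So $W$ decreases on each half of $[0,1]$, jumps down at $1/2$, and takes values in $(0,2)$. The identity $W(t)+W(1-t)=2$ for $t\neq1/2$ holds by definition.

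\medskip\noindent\emph{The range $t<1/2$.} Here $W=p+p/(1-t)$ and $p'=-p/(1-t)^2$. Hence
\[
K'=-p+(1-t)p'=-W,\qquad D=t\,p\ge0 .
\]
So $0\le 2p\le W$, and both \eqref{eq:wait} and \eqref{eq:choice} hold with equality.

\medskip\noindent\emph{The range $t\ge1/2$.} Put $r(s)=(1-s)/s$. Since $r'(s)=-1/s^2$, we have
\begin{equation}\label{eq:moments}
\int_t^1\frac{1-s}{s^3}\,ds=\frac{r(t)^2}{2},\qquad \int_t^1 r(s)\,\frac{1-s}{s^3}\,ds=\frac{r(t)^3}{3}.
\end{equation}
By the first identity, $2p(t)$ is a weighted average of $W$ over $[t,1]$. So $0\le2p\le W$, and $p$ is continuous at $1$. Differentiating gives
\[
p'=-\frac{W-2p}{t(1-t)},\qquad K'=-p-\frac{W-2p}{t}.
\]
Hence $W-p+K'=(W-2p)(1-1/t)=-D/t$, which is \eqref{eq:choice}. Also,
\[
W+K'=\frac{(2-t)\,p-(1-t)\,W}{t}.
\]
Since $(2-t)/3\ge1-t$ for $t\ge1/2$, constraint \eqref{eq:wait} follows once we show that $p\ge W/3$.

For $s\in[1/2,1]$, we have
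\[
W(s)+s(1-s)W'(s)=2-C\,e^{-1/s}\Bigl(1+\frac1{s^2}\Bigr)\ \ge\ 2-\frac{2C}{e}\ >\ 0 .
\]
The first inequality holds because $e^{-z}(1+z^2)$ has derivative $-e^{-z}(z-1)^2\le0$. The second is \eqref{eq:ends}. The left side equals $(1-s)^2\,(W/r)'(s)$, so $W/r$ is increasing on $[1/2,1)$. Thus $W(s)\ge W(t)\,r(s)/r(t)$ for $s\ge t$. Substituting this into the definition of $p$ and using the second identity in \eqref{eq:moments} gives $p(t)\ge W(t)/3$.

\medskip\noindent\emph{Continuity at $1/2$.} The substitution $z=1/s$ gives
\[
\int_t^1\omega(s)\,\frac{1-s}{s^3}\,ds=\int_1^{1/t}e^{-z}(z^2-1)\,dz=\frac4e-e^{-1/t}\Bigl(1+\frac1t\Bigr)^2 .
\]
Therefore
\begin{equation}\label{eq:pclosed}
p(t)=1-C\,\frac{4t^2/e-e^{-1/t}(1+t)^2}{(1-t)^2}\qquad\text{for }\tfrac12\le t<1 .
\end{equation}
In particular,
\[
p(1/2)=1-C\,\frac{4e-9}{e^2}=\frac1{4(e-2)}=Ce^{-2},
\]
which is the limit of $p$ from the left. So $K$ is continuous on $[0,1]$. Its derivative is bounded on each half, so it is absolutely continuous.
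\end{proof}

\begin{lemma}\label{lem:value}
The value of $(W,p)$ is
\[
\Gamma=\frac14+\frac{e^2}{2(e-2)}\int_{1/2}^1\frac{(1+3t)\,e^{-1/t}-4t^2/e}{1-t}\,dt\ >\ 0.58 .
\]
\end{lemma}

The proof is a short calculation, given under Deferred Proofs.

\section{Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the feasible pair of Lemma~\ref{lem:feasible}, and let $z$ be a maximum fractional matching. Then
\[
\Gamma\,\nu_f(G)\ \le\ \sum_{uv\in E}z_{uv}\,\E[g(u)+g(v)]\ \le\ \sum_{v\in V}\E[g(v)]\ =\ \E\sum_{e\in M}W(t_e)\ \le\ \E|M| .
\]
The first step is Lemma~\ref{lem:edge}. The second uses that $z$ is a fractional matching and that gains are nonnegative. The last two are \eqref{eq:total} and Lemma~\ref{lem:weight}. By Lemma~\ref{lem:value}, $\Gamma>0.58$.
\end{proof}

A triangle has $\nu_f=3/2$ and no matching with more than one edge. So no algorithm can guarantee more than $\frac23\nu_f(G)$ on all graphs. We leave open whether \ranking{}, or any other online algorithm, attains this bound.

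\section*{Deferred Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:value}]
Replacing $t$ by $1-t$ gives $\int_0^{1/2}K=C\int_{1/2}^1t\,e^{-1/t}\,dt$. By \eqref{eq:pclosed},
\[
\int_{1/2}^1K=\frac18+C\int_{1/2}^1\frac{(1+t)^2e^{-1/t}-4t^2/e}{1-t}\,dt .
\]
Adding the two and using $t(1-t)+(1+t)^2=1+3t$ gives the formula for $\Gamma$.

To bound it, let $z=1-t$ and $\phi(z)=e^{-z/(1-z)}$, so that $e^{-1/t}=\phi(z)/e$. Then
\[
\Gamma=\frac14+\frac{e}{2(e-2)}\,I,\qquad I=\int_0^{1/2}\frac{(4-3z)\,\phi(z)-4(1-z)^2}{z}\,dz .
\]
The function $\phi$ satisfies $(1-z)^2\phi'+\phi=0$. Consider the polynomial
\[
P(z)=1-z-\frac{z^2}{2}-\frac{z^3}{6}+\frac{z^4}{24}+\frac{19z^5}{120}+\frac{151z^6}{720}+\frac{1091z^7}{5040}+\frac{7841z^8}{40320}.
\]
Expanding shows that
\[
(1-z)^2P'(z)+P(z)=\frac{z^8\,(62728z-56519)}{40320}\ \le\ 0\qquad\text{on }[0,1/2].
\]
So $P/\phi$ is nonincreasing on this interval. It equals $1$ at $z=0$, and hence $\phi\ge P$ on $[0,1/2]$. Replacing $\phi$ by $P$ gives
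\[
I\ \ge\ \int_0^{1/2}\Bigl(1-3z+\tfrac56z^2+\tfrac23z^3+\tfrac{61}{120}z^4+\tfrac{131}{360}z^5+\tfrac{1193}{5040}z^6+\tfrac{37}{288}z^7-\tfrac{7841}{13440}z^8\Bigr)\,dz .
\]
The first two terms contribute $0.125$. Rounding each remaining contribution down, we get
\begin{align*}
I\ &\ge\ 0.125+0.034722+0.010416+0.003177+0.000947\\
&\qquad+0.000264+0.000062-0.000127\ =\ 0.174461 .
\end{align*}
Since $e<2.7183$, we have $\frac{e}{2(e-2)}=\frac12+\frac1{e-2}>1.892$. Therefore $\Gamma>0.25+1.892\cdot0.17446>0.58$.
\end{proof}

\appendix
\section{An Upper Bound for \newest{}}

The graph below is a variant of the ``bomb'' graphs used for upper bounds in~\cite{DF91,CCWZ18}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $1\le i\le n$, take six vertices $a_i,b_i,c_i,d_i,c_i',d_i'$. The edges $a_ib_i$, $c_ic_i'$, and $d_id_i'$ form a perfect matching $M^*$ of size $3n$. Add the edges $a_ic_j$ and $b_id_j$ for all $i$ and $j$. The graph is bipartite, with the vertices of types $a$, $d$, and $c'$ on one side.

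Every edge other than the edges $a_ib_i$ contains a vertex of type $c$ or $d$. Hence
\[
|M|\ \le\ 2n+|\{i:a_ib_i\in M\}| .
\]
By symmetry, it suffices to show that $\Pr[a_1b_1\in M]\to0$ as $n\to\infty$.

Fix an integer $k$. The \emph{window} of $a_1$ consists of the $k$ vertices that arrive right after it. Call $a_1$ \emph{good} if all of the following hold.
\begin{enumerate}
\item At least $k$ vertices arrive after $a_1$.
\item No edge of $M^*$ has both endpoints among $a_1$ and its window.
\item Some prefix of the window contains more vertices of type $c$ than of type $a$.
\end{enumerate}

We claim that a good $a_1$ is matched by the end of its window. Suppose instead that it waits throughout. Then every vertex of type $c$ in the window is matched on arrival to a vertex more recent than $a_1$. By (2), that vertex is not its pendant neighbor, so it has type $a$. Thus in every prefix of the window, the vertices of type $c$ are matched to distinct vertices of type $a$ in the same prefix. This contradicts (3).

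By (2), $b_1$ is not in the window of a good $a_1$. So if $a_1$ is good and precedes $b_1$, then $a_1b_1\notin M$. Define goodness for $b_1$ symmetrically, using the types $b$ and $d$. It follows that $a_1b_1\in M$ only if one of $a_1$ and $b_1$ is not good.

For fixed $k$, conditions (1) and (2) fail with probability $O(1/n)$. As $n\to\infty$, the types in the window converge in distribution to independent uniform types. So the probability that (3) fails tends to $\rho_k$, where $\rho_k$ is the probability that a random walk with steps $+1,-1,0$, taken with probabilities $\frac16,\frac16,\frac23$, stays nonpositive for $k$ steps. Hence
\[
\limsup_{n\to\infty}\ \Pr[a_1b_1\in M]\ \le\ 2\rho_k .
\]
This walk is recurrent, so $\rho_k\to0$ as $k\to\infty$. We conclude that $\E|M|\le2n+o(n)$.
\end{proof}

\end{document}
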